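\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{notation}[equation]{Notation}
\newtheorem{question}[equation]{Question}
\numberwithin{equation}{section}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\RGamma}{\mathrm{R}\Gamma}
\newcommand{\Lot}{\otimes^{\mathrm L}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
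\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\Ah}{\widehat A}

\begin{document}
\title[Perfectoid injective loci of affine rings]{Perfectoid injective loci and absolute integral closures of affine rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be any algebra of finite type over a discrete valuation ring of mixed characteristic. We show that the perfectoid injective locus of $R$ is open in the special fibre. It follows that the perfectoid pure locus is open when $R$ is quasi-Gorenstein. The proof detects local cohomology classes of perfectoid algebras by maps to a $p$-adically completed polynomial ring.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime number $p$, and let $(R,\fm)$ be a commutative noetherian local ring with $p\in\fm$. One says that $R$ is \emph{perfectoid injective} if there is a perfectoid $R$-algebra $C$ such that
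$$H^i_\fm(R)\longrightarrow H^i_\fm(C)$$
is injective for all $i$. If $R\to C$ can be chosen pure, then $R$ is called \emph{perfectoid pure}. These conditions were introduced by Bhatt, Ma, Patakfalvi, Schwede, Tucker, Waldron and Witaszek \cite{Pure} as mixed characteristic counterparts of Du Bois and log canonical singularities; see \cite{Pairs} for a theory of pairs. In characteristic $p$ they amount to $F$-injectivity and $F$-purity.

For a noetherian ring $R$, the \emph{perfectoid injective locus} is the set of $\fp\in\Spec R/pR$ for which $R_\fp$ is perfectoid injective. The perfectoid pure locus is defined in the same way. A basic question about a class of singularities is whether its locus is open. For an $F$-finite ring of characteristic $p$ the answer is yes, because both conditions can be tested on one finite map, the Frobenius. See \cite{DM} for $F$-injectivity over more general rings.

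In mixed characteristic no such finite map is at hand. Dualizing a perfectoid algebra produces an inverse limit, which need not commute with localization. The closest earlier result is that of \cite{Test}. There this difficulty is overcome for test ideals of schemes of finite type over a discrete valuation ring, at the cost of multiplying by a small power of $p$. The authors deduce that the $p$-almost splinter locus of a normal $\QQ$-Gorenstein domain is open, and they expect the same for the splinter locus \cite[\S1.4]{Test}. Perfectoid injectivity does not survive such a perturbation, as the ring $\FF_p$ already shows. To our knowledge, the openness of its locus has remained unsolved.

Nakamura proved \cite{N} that a polynomial ring over a field has full cosupport, so that every non-zero complex, however large, has a non-zero map to a shift of the ring. We need a statement of this kind for individual local cohomology classes.

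Let $V$ be a complete discrete valuation ring of characteristic zero with uniformizer $p$, and set $A=V[X_1,\ldots,X_n]$. A hat always denotes $p$-adic completion, and $A^+$ is the integral closure of $A$ in an algebraic closure of its quotient field. Let $\fp$ be a prime ideal of $A$ containing $p$, and let $E=E_A(A/\fp)$ be the injective hull of $A/\fp$. Since $\Ah\Lot_AE\cong E$, each $\varphi\in\Ext^c_A(B,\Ah)$ induces a map $\varphi_*:\Tor^A_c(B,E)\to E$ for any $A$-module $B$.

\begin{theorem}\label{main theorem}
Let $B$ be a reduced quotient ring of $A^+$ and $c$ be an integer. For every non-zero $\eta\in\Tor^A_c(B,E)$, there is $\varphi\in\Ext^c_A(B,\Ah)$ with $\varphi_*(\eta)\neq0$.
\end{theorem}

The point is that the module $\Ext^c_A(B,\Ah)$ does not depend on $\fp$. From this we obtain our main result.

\begin{corollary}\label{main cor}
Let $R$ be an algebra of finite type over a discrete valuation ring of mixed characteristic $(0,p)$. Then the perfectoid injective locus of $R$ is open in $\Spec R/pR$.
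\end{corollary}

The ring $R$ need not be flat, normal, equidimensional or Cohen--Macaulay.

Section 2 derives both results from one proposition on projective space. That proposition is proved in Section 3. In Section 4 we treat the perfectoid pure locus of a quasi-Gorenstein ring and show that a perfectoid pure Gorenstein affine ring splits from a perfectoid algebra after completion. We also confirm the expectation of \cite{Test} over a complete discrete valuation ring.

\begin{remark}
One step of the proof parallels \cite[\S2]{N}. Nakamura takes a vanishing statement that is insensitive to finite extensions and uses Noether normalization to move it between polynomial rings and all affine domains. He then assembles those domains into a \v{C}ech complex, which represents an injective hull. We use Noether normalization in a similar way, with $A^+$ as the large module in place of the quotient field. Here the vanishing statement is a theorem of Bhatt \cite{B} and Hochster--Huneke \cite{HH}, and it is moved to $(A/\mathfrak q)^+$ for every prime $\mathfrak q$.

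One \v{C}ech complex is not enough to assemble $B$ from these rings, so we use a functor on sheaves. It is an elementary variant of the Riemann--Hilbert functors of Bhatt and Lurie, see \cite{BL} and \cite[\S1.5]{Test}. The induction at the end of Section 3 follows the construction of perverse truncations in \cite{BBD}; compare \cite{BBLSZ} in characteristic $p$. In contrast to \cite{Test}, no almost mathematics is involved.
\end{remark}

\section{Proof of main result}

In this section and the next, $V$ and $A$ are as in Theorem \ref{main theorem}. We put $k=V/pV$ and $K=V[1/p]$.

\begin{notation}
Regard $\Spec A$ as a standard chart of $\PP=\PP^n_V$. For an integral scheme $X$, let $X^+$ be its normalization in an algebraic closure of its function field. Set $T=\PP^+$, with structure map $\nu:T\to\PP$. Closed subsets of $T$ are given the reduced structure.

Let $\mathrm D_p$ be the derived category of bounded above complexes of quasi-coherent sheaves on $\PP$ with $p$-power torsion cohomology. For a complex $X$, we write $\RGamma_pX$ for the total complex of $X\to X[1/p]$. For a quasi-coherent sheaf $M$, let $\dim M$ be the supremum of $\dim\overline{\{x\}}$ over the points $x$ with $M_x\ne0$, so that $\dim 0=-\infty$. For $j\in\ZZ$, define
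\begin{align*}
\cL^j&=\{X\in\mathrm D_p\mid \dim H^i(X)\le j-i\text{ for all }i\},\\
\cH^j&=\{X\in\mathrm D_p\mid H^i(\PP,X(-b))=0\text{ for all }i<j\text{ and }b\ge1\}.
\end{align*}
Both classes are closed under extensions, and we have $\cL^j[-1]=\cL^{j+1}$ and $\cH^j[-1]=\cH^{j+1}$. As usual, $\cL^{j-1}*\cH^j$ denotes the class of objects $X$ that lie in a triangle $Q\to X\to G\to Q[1]$ with $Q\in\cL^{j-1}$ and $G\in\cH^j$.
\end{notation}

The next proposition is proved in Section 3.

\begin{proposition}\label{decomposition}
For every closed subset $Z$ of $T$ and every integer $j$, we have $\RGamma_p\nu_*\cO_Z\in\cL^{j-1}*\cH^j$.
\end{proposition}

Let $\fp$ and $E$ be as in the introduction, and put $h=\hgt\fp$. The \v{C}ech complex on a regular system of parameters of $A_\fp$ is a bounded complex of flat modules quasi-isomorphic to $E[-h]$. Hence there are natural isomorphisms
\begin{equation}\label{cech}
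H^{h-c}_\fp(X_\fp)\cong H^{-c}(X\Lot_AE)
\end{equation}
for all $X\in\mathrm D(A)$. We write $G_A\in\mathrm D(A)$ for the restriction of $G\in\mathrm D_p$ to $\Spec A$.

\begin{lemma}\label{detection}
Let $G\in\cH^j$ and $c=n+1-j$. For every non-zero $\eta\in H^{-c}(G_A\Lot_AE)$, there is a morphism $\varphi:G_A\to\Ah[c]$ in $\mathrm D(A)$ with $\varphi_*(\eta)\ne0$.
\end{lemma}

\begin{proof}
Apply Beilinson's resolution of the diagonal \cite{Be}, whose terms are $\cO(-b)\boxtimes\Omega^b(b)$ for $0\le b\le n$, to $G(-1)$. It shows that $G$ is a finite iterated extension of the complexes
$$C_b\Lot_V\Omega^b(b+1)[b],\qquad C_b=\RGamma(\PP,G(-b-1)),\qquad 0\le b\le n.$$
Each $C_b$ is bounded and has torsion cohomology, which lies in degrees $\ge j$. So it is represented by a bounded complex of direct sums of copies of $K/V$ placed in degrees $\geq j$. Put $\Theta=\RGamma_pA\cong(A\otimes_VK/V)[-1]$. As $\Omega^b(b+1)$ is free on $\Spec A$, we see that $G_A$ is a finite iterated extension of objects $\Theta^{(S)}[i]$, where $S$ is a set and $i\le 1-j+n=c$.

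Consider the following two conditions on $X\in\mathrm D(A)$.

(a) $\Hom_{\mathrm D(A)}(X,\Ah[c+1])=0$.

(b) For every non-zero $\eta\in H^{-c}(X\Lot_AE)$, there is $\varphi:X\to\Ah[c]$ with $\varphi_*(\eta)\ne0$.

Let $X=\Theta^{(S)}[i]$ with $i\le c$. Then (a) holds since $\RHom_A(\Theta,\Ah)\cong\Ah$. We have $X\Lot_AE\cong E^{(S)}[i]$. Thus (b) is empty if $i<c$, and for $i=c$ it is obtained from the projections followed by $\Theta\to\Ah$.

It remains to consider a triangle $X'\to X\to X''\to X'[1]$ in which $X'$ and $X''$ satisfy (a) and (b). Clearly $X$ satisfies (a). If a non-zero class $\eta$ for $X$ has non-zero image for $X''$, we use (b) for $X''$. Otherwise $\eta$ comes from a non-zero class $\eta'$ for $X'$, and we choose $\varphi':X'\to\Ah[c]$ with $\varphi'_*(\eta')\ne0$. By (a) for $X''$, the morphism $\varphi'$ extends to $X$. Hence $X$ satisfies (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main theorem}]
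Let $Z$ be the closure of $\Spec B$ in $T$, and set $j=n+1-c$. Proposition \ref{decomposition} gives a triangle
$$Q_A\to\RGamma_pB\to G_A\to Q_A[1]$$
with $Q\in\cL^{j-1}$ and $G\in\cH^j$. Put $d=\dim A/\fp$, so that $h-c=j-d$. The support of $H^i(Q_A)_\fp$ has dimension at most $j-1-i-d$. Grothendieck's vanishing theorem therefore gives $H^{j-d}_\fp((Q_A)_\fp)=0$, that is, $H^{-c}(Q_A\Lot_AE)=0$ by (\ref{cech}).

Since $\RGamma_pB\Lot_AE\cong B\Lot_AE$, the class $\eta$ has non-zero image in $H^{-c}(G_A\Lot_AE)$. By Lemma \ref{detection}, some morphism $\RGamma_pB\to\Ah[c]$ does not kill $\eta$. This morphism factors through $B$, because $\RHom_A(B[1/p],\Ah)=0$.
\end{proof}

Let $N$ be a finitely generated $A$-module and $\alpha:N\to B$ be an $A$-linear map, with $B$ as in Theorem \ref{main theorem}. We define a finitely generated $\Ah$-module
$$D^c(\alpha)=\Coker\big(\Ext^c_A(B,\Ah)\to\Ext^c_A(N,\Ah)\big).$$
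It is zero unless $0\le c\le n+1$.

\begin{corollary}\label{coherent}
Let $\fp$ be a prime ideal of $A$ of height $h$ with $p\in\fp$. The map $H^{h-c}_\fp(N_\fp)\to H^{h-c}_\fp(B_\fp)$ induced by $\alpha$ is injective if and only if $\fp$ is not in the support of the finitely generated $A/pA$-module $D^c(\alpha)/pD^c(\alpha)$.
\end{corollary}

\begin{proof}
By (\ref{cech}), the map in question is $\Tor^A_c(\alpha,E)$. As $N$ has a finite resolution by finitely generated projective modules and $E$ is injective, the pairing $(\varphi,\eta)\mapsto\varphi_*(\eta)$ yields
$$\Tor^A_c(N,E)\cong\Hom_{\Ah}(\Ext^c_A(N,\Ah),E).$$
By Theorem \ref{main theorem}, an element on the left maps to zero in $\Tor_c^A(B,E)$ exactly when it is killed by the image of $\Ext^c_A(B,\Ah)$. So the kernel is $\Hom_{\Ah}(D^c(\alpha),E)$. This module is $p$-power torsion, and its submodule killed by $p$ is $\Hom_A(D^c(\alpha)/pD^c(\alpha),E)$. The assertion follows.
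\end{proof}

\begin{remark}\label{perfectoid facts}
We use the following facts about perfectoid rings.

(i) A perfectoid ring is reduced and $p$-adically complete, see \cite[\S2.1]{CS}.

(ii) Suppose that a $p$-torsion-free ring $S$ contains a $p$th root $\varpi$ of $p$, and that the Frobenius $S/\varpi S\to S/pS$ is bijective. Then $\widehat S$ is perfectoid, see \cite[Lemma 3.10]{BMS1}. This applies to $A^+$ and its localizations.

(iii) A $p$-adically completed tensor product of perfectoid rings over a perfectoid ring is perfectoid. So is the completion of the quotient of a perfectoid ring by a set of elements, each of which has a $p$th root in that set. See \cite[Proposition 2.1.11]{CS}. In particular, every reduced quotient of a localization of $A^+$ has perfectoid completion.

(iv) Every perfectoid ring has a $p$-completely faithfully flat perfectoid extension in which all elements have compatible systems of $p$-power roots. This is Andr\'e's flatness lemma \cite[Theorem 7.14]{BS}.
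\end{remark}

One algebra now suffices to test perfectoid injectivity at all points. Local criteria of this kind are given in \cite{Pure}.

\begin{lemma}\label{test algebra}
Let $R=A/I$ and $B=A^+/\sqrt{IA^+}$. Let $\fp$ be a prime ideal of $A$ containing $I$ and $p$. Then $R_\fp$ is perfectoid injective if and only if $H^i_\fp(R_\fp)\to H^i_\fp(B_\fp)$ is injective for all $i$.
\end{lemma}

\begin{proof}
The completion of $B_\fp$ is perfectoid by Remark \ref{perfectoid facts}(iii). Being reduced, $B_\fp$ has bounded $p$-power torsion, so completion does not change its local cohomology at $\fp$. This proves the ``if'' part.

Conversely, let $C$ be a perfectoid $R_\fp$-algebra with $H^i_\fp(R_\fp)\to H^i_\fp(C)$ injective for all $i$. If $C\to C'$ is $p$-completely faithfully flat, then $-\Lot_CC'$ is exact on $p$-power torsion modules $M$, and $M\to M\otimes_CC'$ is injective for such $M$. Hence $H^i_\fp(C)\to H^i_\fp(C')$ is injective. By Remark \ref{perfectoid facts}(iv), we may thus assume that all elements of $C$ have compatible $p$-power roots.

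Let $A_\infty$ be obtained from $A$ by freely adjoining compatible $p$-power roots of $p$, of the $X_i$, and of lifts to $V$ of a $p$-basis of $k$. Then $A\to C$ extends to $A_\infty$, and $\widehat{A_\infty}$ is perfectoid by Remark \ref{perfectoid facts}(ii). Moreover $A_\infty$ is a directed union of finite extensions $A'$ of $A$, each of which is a polynomial ring over a discrete valuation ring. We may therefore embed $A_\infty$ in $A^+$.

By \cite[Theorem 1.1]{B}, $A^+/pA^+$ is Cohen--Macaulay over $A'/pA'$. Since $A'$ is regular, it is faithfully flat over $A'/pA'$, and hence over $A_\infty/pA_\infty$. So the derived $p$-completion $C'$ of $C\Lot_{A_\infty}A^+$ is $p$-completely faithfully flat over $C$. By \cite[Lemma 4.7]{BMS2} it is the ordinary completion of $C\otimes_{A_\infty}A^+$, which is perfectoid by Remark \ref{perfectoid facts}(iii).

As $C'$ is reduced and $IC'=0$, the map $R_\fp\to C'$ factors through $B_\fp$. It is injective on local cohomology, and so is $R_\fp\to B_\fp$.
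\end{proof}

\begin{proof}[Proof of Corollary \ref{main cor}]
Perfectoid rings are $p$-adically complete, so the perfectoid injectivity of a local ring depends only on its $p$-adic completion. We may thus assume that the base ring is complete. By Cohen's structure theorem it is then finite over a ring $V$ as above, and we can write $R=A/I$. Let $\alpha:R\to A^+/\sqrt{IA^+}$ be the canonical map. By Lemma \ref{test algebra} and Corollary \ref{coherent}, the complement of the perfectoid injective locus is the support of $\bigoplus_{c=0}^{n+1}D^c(\alpha)/pD^c(\alpha)$, which is closed.
\end{proof}

\section{Sheaves and absolute integral closures}

The purpose of this section is to prove Proposition \ref{decomposition}. We first move the vanishing theorem that we need from projective spaces to all subvarieties.

\begin{proposition}[{Bhatt \cite[Theorem 1.6(2)]{B}, Hochster--Huneke \cite[Theorem 1.2]{HH}}]\label{vanishing}
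Let $X$ be $\PP^e_V$ or $\PP^e_k$. Then $H^i(X^+,\cO_{X^+}(-b)/p\cO_{X^+}(-b))=0$ for all $i<e$ and $b\ge1$.
\end{proposition}

The cited theorems kill these cohomology classes on finite covers, and the statement above is their limit. They also contain the next lemma, but Noether normalization shows that it is a statement about projective space alone.

\begin{lemma}\label{normalization}
Let $Z$ be an integral closed subscheme of $\PP$ and $e=\dim(Z\cap\PP^n_k)$. Then the direct image of $\cO_{Z^+}/p\cO_{Z^+}$ on $\PP$ belongs to $\cH^e$.
\end{lemma}

\begin{proof}
Replacing $V$ by a finite unramified extension, and $Z$ by a component of its base change, does not alter $Z^+$. So we may assume that there are $e+1$ linear forms over $V$ with no common zero on $Z\cap\PP^n_k$. As $Z$ is proper over $V$, they have no common zero on $Z$. They define a finite surjection $Z\to X$, where $X=\PP^e_V$ if $Z$ is flat over $V$ and $X=\PP^e_k$ otherwise. This identifies $Z^+$ with $X^+$, compatibly with $\cO(1)$. Now apply Proposition \ref{vanishing}.
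\end{proof}

\begin{lemma}\label{sum}
Let $I$ and $J$ be radical ideals of $A^+$, and set $\fa=I+J$. Then multiplication by $p$ is bijective on $\sqrt\fa/\fa$.
\end{lemma}

\begin{proof}
Each element of $I\cup J$ has a $p$th root in $I\cup J$. So the completion of $A^+/\fa$ is reduced by Remark \ref{perfectoid facts}. Hence any $z\in\sqrt\fa$ can be written as $z=a+p^2w$ with $a\in\fa$ and $w\in A^+$. Then $pw\in\sqrt\fa$, which proves surjectivity.

For injectivity, it is now enough to show that the $p$-power torsion of $A^+/\fa$ is killed by $p$. Choose $\varpi$ with $\varpi^p=p$, and suppose that $\varpi^sw\in\fa$ with $s\ge p$. We can write
$$\varpi^sw=u^p-v^p=\prod_{\zeta^p=1}(u-\zeta v)$$
with $u\in I$ and $v\in J$. Since $(u-\zeta v)^p\equiv u^p-v^p\equiv0$ modulo $p$ and $A^+$ is normal, each factor is divisible by $\varpi$. Dividing the $p-1$ factors with $\zeta\ne1$ by $\varpi$, we get $\varpi^{s-(p-1)}w\in(u-v)A^+\subseteq\fa$. Repeating this gives $pw\in\fa$.
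\end{proof}

\begin{notation}
Let $T_\eta=\nu^{-1}(\PP^n_K)$ and $T_s=\nu^{-1}(\PP^n_k)$; the scheme $T_s$ is perfect. We treat two cases at once:
$$(Y,Y^\circ,\Lambda)=(T,T_\eta,\ZZ)\qquad\text{or}\qquad(Y,Y^\circ,\Lambda)=(T_s,T_s,\FF_p).$$
For an open subset $U$ of $Y$, let $\cJ_U\subseteq\nu_*\cO_Y$ be the radical ideal sheaf of $Y\setminus U$. It is quasi-coherent on $\PP$ and flat over $\Lambda$. The assignment $U\mapsto\cJ_U$ preserves finite intersections and directed unions, and $\cJ_\emptyset=0$. Moreover
\begin{equation}\label{MV}
\RGamma_p\big(\cJ_{U\cup U'}/(\cJ_U+\cJ_{U'})\big)=0.
\end{equation}
For $Y=T$ this is Lemma \ref{sum}. For $Y=T_s$ it holds because a sum of radical ideals in a perfect ring is radical.

For a presheaf $F$ of $\Lambda$-modules on $Y$, let $\beta(F)$ be the bar complex with
$$\beta(F)^{-q}=\bigoplus_{U_0\subseteq\cdots\subseteq U_q}F(U_q)\otimes_\Lambda\cJ_{U_0}\qquad(q\ge0).$$
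We extend $\beta$ to bounded above complexes by totalization, and set $\rho=\RGamma_p\circ\beta$. As a functor from presheaves to complexes, $\rho$ is exact and commutes with direct limits, and its values lie in degrees $\le1$.

Let $h_U$ be the presheaf with value $\Lambda$ on the open subsets of $U$ and value $0$ elsewhere. The poset of open subsets of $U$ has a largest element, so the natural map $\beta(h_U)\to\cJ_U$ is a quasi-isomorphism.
\end{notation}

\begin{lemma}\label{descent}
If the sheafification of $F$ is zero, then $\rho(F)$ is acyclic.
\end{lemma}

\begin{proof}
For a family $\cU$ of open sets with union $U$, let $h_\cU\subseteq h_U$ be the sum of the $h_W$ with $W\in\cU$. We claim that $\rho(h_U/h_\cU)$ is acyclic. This is clear if $\cU$ has at most one member, and it is (\ref{MV}) if $\cU$ has two members. Let $\cU=\{U_1,\ldots,U_r\}$ and $U'=U_1\cup\cdots\cup U_{r-1}$. The exact sequence
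$$0\to h_{\{U_i\cap U_r\}_{i<r}}\to h_{\{U_i\}_{i<r}}\oplus h_{U_r}\to h_\cU\to0$$
maps to the corresponding sequence for $\{U',U_r\}$. By induction on $r$, the map $\rho(h_\cU)\to\rho(h_{\{U',U_r\}})$ is a quasi-isomorphism, and the claim follows for finite families. The general case is a direct limit of these.

Every section of $F$ vanishes on some covering. So $F$ is a quotient of a direct sum of presheaves $h_U/h_\cU$, and the kernel $F_1$ again has zero sheafification. Iterating, we get $\rho(F)\cong\rho(F_r)[r]$ for every $r$. The right-hand side lies in degrees $\le1-r$, so $\rho(F)$ is acyclic.
\end{proof}

It follows that $\rho$ inverts every map of bounded above complexes of presheaves whose sheafification is a quasi-isomorphism. Thus it induces a triangulated functor
$$\rho=\rho_Y:\mathrm D^-(Y,\Lambda)\longrightarrow\mathrm D_p$$
on the derived category of Zariski sheaves of $\Lambda$-modules, and this functor is compatible with direct limits of sheaves. Let $U'\subseteq U$ be open and $M$ be a $\Lambda$-module. Write $M_\Sigma$ for the constant sheaf $M$ on $\Sigma=U\setminus U'$, extended by zero. It is the sheafification of $M\otimes_\Lambda(h_U/h_{U'})$, so
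\begin{equation}\label{value}
\rho(M_\Sigma)\cong\RGamma_p\big(M\Lot_\Lambda(\cJ_U/\cJ_{U'})\big).
\end{equation}

\begin{lemma}\label{special fibre}
If $F\in\mathrm D^-(T,\ZZ)$ restricts to zero on $T_\eta$, then
$$\rho_T(F)\cong\rho_{T_s}(F|_{T_s}\Lot_\ZZ\FF_p).$$
\end{lemma}

\begin{proof}
Write $\cJ^s$ for the ideals attached to $T_s$. For each open subset $U$ of $T$, there is an exact sequence
$$0\to\cJ_{U\cap T_\eta}\to\cJ_U\to\cJ^s_{U\cap T_s}\to0,$$
natural in $U$. Indeed, the image of $\cJ_U$ in the perfect algebra $\nu_*\cO_{T_s}$ is closed under $p$th roots, hence is a radical ideal.

Resolve $F$ by a bounded above complex $L$ of direct sums of presheaves $h_U$. Replacing each $h_U$ by $h_{U\cap T_\eta}$ gives a complex $L'$ with acyclic sheafification. Replacing each $h_U$ by the presheaf $h_{U\cap T_s}$ of $\FF_p$-modules on $T_s$ gives a complex $L^s$, whose sheafification represents $F|_{T_s}\Lot_\ZZ\FF_p$. The sequences above yield a triangle $\rho_T(L')\to\rho_T(L)\to\rho_{T_s}(L^s)\to\rho_T(L')[1]$, and its first term is zero.
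\end{proof}

Set $X=\nu(Y^\circ)$, which is $\PP^n_K$ or $\PP^n_k$. For $x\in X$, let $d(x)$ be the dimension of the closure of $x$ in $X$. It equals the dimension of the special fibre of the closure of $x$ in $\PP$. For $y\in Y^\circ$, put $d(y)=d(\nu(y))$. The fibre $Y_x=\nu^{-1}(x)$ is a profinite set, and $\iota_x:Y_x\to Y$ denotes the inclusion. A sheaf is called \emph{torsion} if its stalks are $p$-power torsion.

We use three standard facts on spectral spaces, see \cite{St}. A pro-constructible subset contains the generic points of its closure. Higher direct images along a spectral map commute with direct limits. Sheaves on a profinite set have no higher cohomology, so that $\mathrm R\iota_{x*}=\iota_{x*}$.

\begin{lemma}\label{estimates}
Let $e\ge0$.

{\rm(i)} Let $F$ be a torsion sheaf on $Y$ whose stalks are non-zero only at points $y\in Y^\circ$ with $d(y)\le e$. Then $\rho(F)\in\cL^e$.

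{\rm(ii)} Let $x\in X$ with $d(x)=e$, and let $\cG$ be a torsion sheaf on $Y_x$. Then $\rho(\iota_{x*}\cG)\in\cH^e$.
\end{lemma}

\begin{proof}
(i) Take a section of $F$ over a quasi-compact open set $U$, and let $\Sigma\subseteq U$ be its support. The section is killed by some $p^m$ and defines a map $(\Lambda/p^m\Lambda)_\Sigma\to F$. The set $\nu(\Sigma)$ is pro-constructible, so it contains the generic points of its closure $Z$ in $\PP$. Hence $\dim(Z\cap\PP^n_k)\le e$. By (\ref{value}), $\rho((\Lambda/p^m\Lambda)_\Sigma)$ has cohomology in degrees $\le0$, supported on $Z\cap\PP^n_k$. So it lies in $\cL^e$.

Now $F$ is a quotient of a direct sum of such sheaves, and the kernel $F_1$ satisfies the same hypothesis as $F$. Iterating, we see that $\rho(F)$ is an iterated extension of objects of $\cL^e$ and $\rho(F_r)[r]$. The latter lies in degrees $\le1-r$, so it belongs to $\cL^e$ for $r\geq n+1$.

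(ii) Fix $i<e$ and $b\ge1$, and set $\Psi(\cG)=H^i(\PP,\rho(\iota_{x*}\cG)(-b))$. This is an additive functor that commutes with direct limits.

Suppose first that $\cG$ is a skyscraper sheaf at $y\in Y_x$ with stalk $M$. Then $\iota_{x*}\cG$ is the constant sheaf $M$ on the closure of $y$. This closure is $Z^+$, where $Z$ is the closure of $x$ in $\PP$. By (\ref{value}), we have $\rho(\iota_{x*}\cG)\cong M\otimes_\Lambda\nu_*\cO_{Z^+}$, as $\cO_{Z^+}$ is flat over $\Lambda$. Since $M$ is a union of finite $p$-groups, Lemma \ref{normalization} gives $\Psi(\cG)=0$.

In general, let $\xi\in\Psi(\cG)$ and $y\in Y_x$. The direct limit of the summands $\cG_W$ of $\cG$, taken over the clopen neighbourhoods $W$ of $y$, is a skyscraper sheaf. So $\xi$ maps to zero in some $\Psi(\cG_W)$. By compactness there is a finite clopen partition of $Y_x$ into sets $W$ with this property. As $\Psi(\cG)$ is the direct sum of the corresponding $\Psi(\cG_W)$, we get $\xi=0$.
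\end{proof}

\begin{proof}[Proof of Proposition \ref{decomposition}]
Fix $j$. For $-1\le e\le n$, consider the following statement.

\smallskip
$(*_e)$ Let $F\in\mathrm D^{\mathrm b}(Y,\Lambda)$ have torsion cohomology sheaves, and assume that $F_y=0$ for all $y\in Y^\circ$ with $d(y)>e$. Then $\rho(F)\in\cL^{j-1}*\cH^j$.
\smallskip

We show that $(*_{e-1})$ implies $(*_e)$ for $e\ge0$. Put $Y^e=\{y\in Y^\circ\mid d(y)\ge e\}$. This is an intersection of quasi-compact open subsets of $Y$. Hence the inclusion $\iota:Y^e\to Y$ is a spectral map, and $\iota^*\mathrm R\iota_*$ is the identity.

The fibres $Y_x$ with $d(x)=e$ are closed in $Y^e$, and the cohomology sheaves of $\iota^*F$ vanish outside their union. The support of a section over a quasi-compact open set meets only finitely many of these fibres, because its image in $X$ contains the generic points of its closure. So each cohomology sheaf of $\iota^*F$ is the direct sum of its restrictions to these fibres.

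Set $q=j-e$ and $F'=\mathrm R\iota_*\tau^{\ge q}\iota^*F$. By the previous paragraph, $F'$ is bounded, and its cohomology sheaves lie in degrees $\ge q$ and have the form $\bigoplus_{d(x)=e}\iota_{x*}\cG_x$ with $\cG_x$ torsion. Lemma \ref{estimates}(ii) gives $\rho(F')\in\cH^{e+q}=\cH^j$.

Form a triangle $F''\to F\to F'\to F''[1]$. Then $F''_y\cong\tau^{<q}F_y$ for all $y\in Y^e$. Let $F'''$ be the extension by zero of the restriction of $\tau^{<q}F''$ to the open subset $Y^\circ$ of $Y$. Lemma \ref{estimates}(i) applies to its cohomology sheaves, and so $\rho(F''')\in\cL^{e+q-1}=\cL^{j-1}$. The cone of $F'''\to F''$ has zero stalks on $Y^e$, so $(*_{e-1})$ applies to it. Since $*$ is associative, we obtain
$$\rho(F)\in\cL^{j-1}*(\cL^{j-1}*\cH^j)*\cH^j=\cL^{j-1}*\cH^j.$$
This proves $(*_e)$.

For $Y=T_s$, the statement $(*_{-1})$ is trivial, so $(*_n)$ holds. By Lemma \ref{special fibre}, this gives $(*_{-1})$ for $Y=T$, and hence $(*_n)$ for $Y=T$. Finally, take $F=(\ZZ[1/p]/\ZZ)_Z[-1]$. Then $\rho_T(F)\cong\RGamma_p\nu_*\cO_Z$ by (\ref{value}).
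\end{proof}

\section{Applications}

In this section, we pass from injectivity on local cohomology to purity. Let $(R,\fm)$ be a noetherian local ring of dimension $m$, and let $E_R$ be the injective hull of $R/\fm$. A ring map $R\to C$ is pure if and only if $E_R\to E_R\otimes_RC$ is injective \cite[Lemma 2.1(e)]{HH2}. Recall that $R$ is quasi-Gorenstein if $H^m_\fm(R)\cong E_R$.

\begin{corollary}\label{pure}
Let $R$ be as in Corollary \ref{main cor}, and assume that $R_\fp$ is quasi-Gorenstein for all $\fp$ containing $p$. Then the perfectoid pure locus of $R$ is open in $\Spec R/pR$.
\end{corollary}

\begin{proof}
A pure map is injective on local cohomology. Conversely, top local cohomology commutes with tensor products. So a map out of a quasi-Gorenstein local ring is pure once it is injective on top local cohomology. Thus the perfectoid pure and perfectoid injective loci coincide, and Corollary \ref{main cor} applies.
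\end{proof}

An $F$-finite $F$-pure ring is $F$-split. Although perfectoid algebras are far from finitely generated, there is an analogous statement for affine Gorenstein rings.

\begin{corollary}
Let $R$ be a Gorenstein ring of finite type over a complete discrete valuation ring of mixed characteristic $(0,p)$. Assume that $R_\fp$ is perfectoid pure for all $\fp$ containing $p$. Then there is a perfectoid $\widehat R$-algebra $C$ such that $\widehat R\to C$ splits as a map of $\widehat R$-modules.
\end{corollary}

\begin{proof}
We may assume that $\Spec R$ is connected. Write $R=A/I$ and $c=\hgt I$, and let $\alpha:R\to B=A^+/\sqrt{IA^+}$ be the canonical map. The $R$-module $\omega=\Ext^c_A(R,A)$ is invertible, and $\RHom_A(R,\Ah)\cong(\omega\otimes_R\widehat R)[-c]$. Hence $D^c(\alpha)$ is the cokernel of the evaluation at $1$,
$$\Hom_R(B,\omega\otimes_R\widehat R)\to\omega\otimes_R\widehat R.$$
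Lemma \ref{test algebra}, Corollary \ref{coherent} and Nakayama's lemma give $D^c(\alpha)=0$. Tensoring with $\omega^{-1}$, we find an $R$-linear map $B\to\widehat R$ that sends $1$ to $1$. Its completion splits $\widehat R\to\widehat B$, and $\widehat B$ is perfectoid by Remark \ref{perfectoid facts}(iii).
\end{proof}

A noetherian domain $R$ is a splinter if it splits from every module-finite extension, or equivalently if $R\to R^+$ is pure. In characteristic $p$, the splinter locus of an affine ring is open by a theorem of Datta and Tucker \cite{DT}. The following is the statement expected in \cite[\S1.4]{Test}, over a complete base.

\begin{corollary}\label{splinter}
Let $R$ be a normal $\QQ$-Gorenstein domain, flat and of finite type over a complete discrete valuation ring of mixed characteristic $(0,p)$. Then $\{\fp\in\Spec R\mid R_\fp\text{ is a splinter}\}$ is open.
\end{corollary}

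\begin{proof}
Choose a divisorial ideal $\omega$ of $R$ isomorphic to the canonical module. Shrinking $\Spec R$, we may assume that $\omega^{(r)}=fR$ for some $r\ge1$ and $f\in R$. Define $\alpha:\omega\to R^+$ by $\alpha(w)=wf^{-1/r}$. The induced map $\omega\otimes_RR^+\to R^+$ is bijective at the primes of $R$ of height at most one. So, for $\fp\in\Spec R$ of height $m$, we have
$$H^m_\fp(\omega_\fp)\otimes_RR^+\cong H^m_\fp(R^+_\fp).$$
As $H^m_\fp(\omega_\fp)$ is the injective hull of the residue field, $R_\fp$ is a splinter if and only if $\alpha$ is injective on $H^m_\fp$.

Write $R=A/I$ and $c=\hgt I$. Then $R^+$ is the quotient of $A^+$ by a prime ideal lying over $I$. By Corollary \ref{coherent}, the primes containing $p$ at which $R$ is not a splinter form the support of $D^c(\alpha)/pD^c(\alpha)$, which is closed. At all other primes, $R_\fp$ is a normal $\QQ$-algebra, and the trace shows that it is a splinter.
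\end{proof}

We have not removed the hypotheses on the canonical module from Corollaries \ref{pure} and \ref{splinter}. To do so by this method, one would need Theorem \ref{main theorem} for modules of the form $\omega\otimes_RB$, and our proof does not cover them.

\begin{question}
Are the perfectoid pure locus and the splinter locus open for every algebra of finite type over a complete discrete valuation ring of mixed characteristic?
\end{question}

\begin{thebibliography}{99}

\bibitem{Be} A. A. Beilinson, \emph{Coherent sheaves on $\PP^n$ and problems of linear algebra}, Funct. Anal. Appl. \textbf{12} (1978), 214--216.

\bibitem{BBD} A. A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem{B} B. Bhatt, \emph{Cohen--Macaulayness of absolute integral closures}, arXiv:2008.08070.

\bibitem{BBLSZ} B. Bhatt, M. Blickle, G. Lyubeznik, A. K. Singh and W. Zhang, \emph{Applications of perverse sheaves in commutative algebra}, arXiv:2308.03155.

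\bibitem{BL} B. Bhatt and J. Lurie, \emph{A Riemann--Hilbert correspondence in positive characteristic}, Camb. J. Math. \textbf{7} (2019), 71--217.

\bibitem{Test} B. Bhatt, L. Ma, Z. Patakfalvi, K. Schwede, K. Tucker, J. Waldron and J. Witaszek, \emph{Test ideals in mixed characteristic: a unified theory up to perturbation}, with an appendix by R. Datta, arXiv:2401.00615.

\bibitem{Pure} B. Bhatt, L. Ma, Z. Patakfalvi, K. Schwede, K. Tucker, J. Waldron and J. Witaszek, \emph{Perfectoid pure singularities}, arXiv:2409.17965.

\bibitem{BMS1} B. Bhatt, M. Morrow and P. Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES \textbf{128} (2018), 219--397.

\bibitem{BMS2} B. Bhatt, M. Morrow and P. Scholze, \emph{Topological Hochschild homology and integral $p$-adic Hodge theory}, Publ. Math. IH\'ES \textbf{129} (2019), 199--310.

\bibitem{BS} B. Bhatt and P. Scholze, \emph{Prisms and prismatic cohomology}, Ann. of Math. (2) \textbf{196} (2022), 1135--1275.

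\bibitem{Pairs} H. Cai, A. Fayolle, L. Ma, K. Schwede, I. Smirnov, K. Tucker and J. Waldron, \emph{Perfectoid pure and signature pairs}, arXiv:2610.22059.

\bibitem{CS} K. \v{C}esnavi\v{c}ius and P. Scholze, \emph{Purity for flat cohomology}, Ann. of Math. (2) \textbf{199} (2024), 51--180.

\bibitem{DM} R. Datta and T. Murayama, \emph{Permanence properties of $F$-injectivity}, arXiv:1906.11399.

\bibitem{DT} R. Datta and K. Tucker, \emph{Openness of splinter loci in prime characteristic}, arXiv:2103.10525.

\bibitem{HH} M. Hochster and C. Huneke, \emph{Infinite integral extensions and big Cohen--Macaulay algebras}, Ann. of Math. (2) \textbf{135} (1992), 53--89.

\bibitem{HH2} M. Hochster and C. Huneke, \emph{Applications of the existence of big Cohen--Macaulay algebras}, Adv. Math. \textbf{113} (1995), 45--117.

\bibitem{N} T. Nakamura, \emph{Cosupports and minimal pure-injective resolutions of affine rings}, arXiv:1801.04476.

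\bibitem{St} The Stacks Project Authors, \emph{The Stacks Project}, chapters ``Topology'' and ``Cohomology of Sheaves''.

\end{thebibliography}
\end{document}
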